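\documentclass[a4paper,10pt]{article}

\usepackage{amsmath,amssymb}
\newtheorem{claim}{Claim}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\qed}{\mbox{\ \rule{.1in}{.1in}}\par\medskip}
\newcommand{\pf}{\noindent\textbf{Proof.} }
\newenvironment{stmt}[1]{\par\medskip\noindent\textbf{#1}\ \itshape}{\par\medskip}

\title{Balanced Convex Partitions of Measures\\ and Continuous Functions in $\R^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle

\begin{abstract}
Sober\'on and Karasev showed that $d$ measures in $\R^d$ can be split evenly by a convex partition into any number $k$ of parts. We determine how many of the measures can be replaced by arbitrary continuous functions of the parts. For $b<d$, one can replace $b$ of them if and only if $b\le 1$ or $k$ is a prime power. We prove one theorem that extends both known positive cases, and we give counterexamples in all the remaining cases. In particular, the generalized Nandakumar--Ramana Rao conjecture is false for every $d\ge3$, every $k$ that is not a prime power, and every convex body.
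\end{abstract}

\section{Introduction}

The ham sandwich theorem provides a hyperplane that halves $d$ given measures in $\R^d$. B\'ar\'any asked whether the two halfspaces can be replaced by any number of convex sets. To state the answer we fix some terms.

A \emph{convex body} is a compact convex set with nonempty interior. Unless we say otherwise, a \emph{measure on} a convex body $K\subset\R^d$ is finite, nonzero, absolutely continuous and concentrated on $K$. It is \emph{nice} if it is positive on all nonempty open subsets of $K$. A \emph{convex partition} of $K$ is a tuple of convex bodies with disjoint interiors whose union is $K$. The partition \emph{balances} a measure or a function if all its parts receive the same value. Throughout the paper $k\ge2$.

\begin{stmt}{Theorem A (Sober\'on \cite{Sob}; Karasev \cite{Kar})}
For every $k$, any $d$ measures on a convex body $K\subset\R^d$ are balanced by some convex partition of $K$ into $k$ parts.
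\end{stmt}

Nandakumar and Ramana Rao \cite{NR} asked for partitions of a convex polygon into convex parts of equal area and equal perimeter. Their question led to two improvements of Theorem A in which measures are replaced by \emph{continuous functions}. By this we mean real functions on the space of convex bodies in $\R^d$ that are continuous in the Hausdorff metric. Every measure is such a function.

\begin{stmt}{Theorem B (Karasev, Hubard and Aronov \cite{KHA}; Blagojevi\'c and Ziegler \cite{BZ})}
If $k$ is a prime power, Theorem A holds for one measure and $d-1$ continuous functions.
\end{stmt}

\begin{stmt}{Theorem C (Akopyan, Avvakumov and Karasev \cite{AAK})}
For every $k$ and $d\ge 2$, Theorem A holds for $d-1$ measures and one continuous function.
\end{stmt}

Our first result contains these three theorems. The case $q=k$ gives Theorem B, and the case $b=1$ gives Theorem C.

\begin{stmt}{Theorem 1.}
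Let $q$ be a prime power dividing $k$, and let $a,b\ge1$ with $a+b=d$. Given measures $\mu_1,\dots,\mu_a$ on $K\subset\R^d$ and continuous functions $f_1,\dots,f_b$, there is a convex partition of $K$ into $k$ parts that balances $\mu_1,\dots,\mu_a$ and $f_1$, and whose parts form groups of size $q$ on each of which $f_2,\dots,f_b$ are constant. It is the restriction of a convex partition of $\R^d$.
\end{stmt}

One would like to remove the groups, that is, to prove Theorem B for every $k$. This is the \emph{generalized Nandakumar--Ramana Rao conjecture} \cite[Conjecture 1.2]{BS}. It holds in the plane by Theorem C. To our knowledge, no case in which $d\ge3$ and $k$ is not a prime power had been decided. Our main result is that all these cases fail, already with two functions.

\begin{stmt}{Theorem 2.}
Suppose that $d\ge3$ and that $k$ is not a prime power. For every convex body $K\subset\R^d$ and every nice measure $\mu_1$ on $K$, there are nice measures $\mu_2,\dots,\mu_{d-2}$ on $K$ and continuous functions $f_1,f_2$ such that no convex partition of $K$ into $k$ parts balances $\mu_1,\dots,\mu_{d-2},f_1,f_2$.
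\end{stmt}

For example, there are two continuous functions that are not balanced by any partition of the ball in $\R^3$ into six convex parts of equal volume. We obtain the exact range in which Theorem A extends.

\begin{stmt}{Corollary 1.}
Let $a\ge1$, $b\ge0$ and $a+b=d$. Every family of $a$ measures and $b$ continuous functions on a convex body in $\R^d$ can be balanced by a convex partition into $k$ parts if and only if $b\le1$ or $k$ is a prime power.
\end{stmt}

For a suitable $K$ the conjecture fails even for functions that are invariant under isometries, as the perimeter is (Corollary 2). In high dimensions it fails by a number of functions that is linear in $d$.

\begin{stmt}{Theorem 3.}
Suppose that $k$ is not a prime power and that $s=\lfloor\frac{d-1}{2k-1}\rfloor\ge2$. For every nice measure $\mu$ on $K\subset\R^d$ there are $d-s+2$ continuous functions that cannot be balanced together with $\mu$ by a convex partition of $K$ into $k$ parts.
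\end{stmt}

We will use two results from equivariant topology. Let $F(\R^d,q)$ be the space of ordered $q$-tuples of distinct points of $\R^d$, and let $W_q\subset\R^q$ be the space of vectors with zero sum. The symmetric group $\Sym_q$ acts on both.

\begin{stmt}{Theorem D (Blagojevi\'c and Ziegler \cite{BZ})}
For $d,q\ge2$, the space $F(\R^d,q)$ has an equivariant deformation retract $X$ that is a finite regular cell complex of dimension $(d-1)(q-1)$ with a free cellular action of $\Sym_q$. If $q$ is a prime power, there is no equivariant map $X\to W_q^{d-1}\setminus\{0\}$.
\end{stmt}

\begin{stmt}{Theorem E (Avvakumov, Karasev and Skopenkov \cite{AKS})}
If $k$ is not a prime power, every finite simplicial complex with a free action of $\Sym_k$ has an equivariant map to $(\R^2)^k\setminus\{(x,\dots,x):x\in\R^2\}$.
\end{stmt}

It was known that the usual equivariant methods cannot prove the conjecture \cite{BZ,BS}. Indeed, if $k$ is not a prime power and the value of a part may depend on the whole partition, there are counterexamples \cite{BZ}. These exist even in the plane, where the conjecture is true. So the difficulty in Theorem 2 is that the value of a part must depend on that part alone.

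The idea is to combine two measures into a complex number $z(C)$ and to take $f=(H^{-1}(z))^2$, where $H$ is a homeomorphism of $\C$. We choose $H$ so that $f$ is balanced only when the two measures are, and so that this solution has degree zero. We choose the measures so that every solution is a stack of layers. Each layer can then recognize its position, and the second layer determines the first one. This is enough to remove the solutions by a small perturbation of $f$. Making a degree vanish with binomial coefficients is an idea from the constructions of equivariant maps in \cite{BZ,AK,AKS}. The proof of Theorem 2 does not use Theorems A--E.

\section{Power Diagrams and Layered Partitions}

If convex bodies converge to a convex body in the Hausdorff metric, then the volume of the symmetric difference tends to $0$. This is why measures are continuous functions. We will also need to take limits of partitions.

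\begin{claim}\label{limits}
Let $K_n\to K$ be convex bodies, and let $(C_1^n,\dots,C_k^n)$ be a convex partition of $K_n$. Suppose that the volumes of the parts are bounded away from $0$. Then a subsequence converges to a convex partition $(C_1,\dots,C_k)$ of $K$. If $\nu_n$ are finite Borel measures on $K_n$, possibly singular, that converge weakly to $\nu$, then $\nu(C_i)\ge\limsup\nu_n(C_i^n)$ along this subsequence.
\end{claim}

\pf By Blaschke's selection theorem we may assume that $C_i^n\to C_i$ for all $i$. The sets $C_i$ cover $K$, and their volumes are positive and add up to the volume of $K$. So they form a convex partition. The closed $\varepsilon$-neighborhood $N$ of $C_i$ contains $C_i^n$ for large $n$, so $\nu(N)\ge\limsup\nu_n(N)\ge\limsup\nu_n(C_i^n)$. Now let $\varepsilon\to0$.\qed

In particular, the convex partitions of $K$ into $k$ parts that balance a given measure form a compact space.

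Given sites $x=(x_1,\dots,x_q)\in F(\R^d,q)$ and real weights $\omega_1,\dots,\omega_q$, the $j$-th cell of the \emph{power diagram} is the set of points $p$ at which $|p-x_i|^2-\omega_i$ is smallest for $i=j$. Let $\mu$ be a nice measure on $K$, and let $\B$ be the space of convex bodies contained in $K$. For $C\in\B$ and $x\in F(\R^d,q)$, exactly one partition
$$P(C,x)=(P_1(C,x),\dots,P_q(C,x))$$
of $C$ balances $\mu$ and is cut by a power diagram with sites $x$ \cite{AHA,KHA}. It is equivariant in $x$ and continuous in $(C,x)$ \cite{AAK,BS}.

For Theorem 2 we have to control all convex partitions. Given affine functions $\ell_1,\dots,\ell_k$, we call a convex partition $(C_1,\dots,C_k)$ \emph{layered} if
$$\ell_i<-1\text{ on }C_j\text{ for }j<i,\qquad \ell_i>1\text{ on }C_j\text{ for }j>i.$$
This is an open condition. The next claim shows that $d-1$ extra measures can force it.

\begin{claim}\label{layers}
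Let $d\ge2$, and let $\mu_1$ be a nice measure on $K\subset\R^d$ with $\mu_1(K)=k$. There are segments $L_2,\dots,L_d\subset K$ and nonconstant affine functions $\ell_1,\dots,\ell_k$, each vanishing at an interior point of $K$, with the following property. Let $\lambda_r$ be the uniform measure of mass $k$ on $L_r$. Then every convex partition of $K$ with $\mu_1(C_i)=1$ and $\lambda_r(C_i)\ge1$ for all $i,r$ is layered after renumbering. If $K$ is a polytope, the segments can be taken in $\partial K$.
\end{claim}

\pf Take a ball in $K$ that touches $\partial K$. Choose orthonormal coordinates $(u,s,t)\in\R^{d-2}\times\R\times\R$ with origin at a touching point and with $K\subset\{t\ge0\}$. Choose $\gamma_1<\dots<\gamma_k$ with $\mu_1\{s\le\gamma_jt\}=j-\frac12$. For $\delta>0$ let $\eta=\delta^{3/2}$. If $K$ is a polytope, the origin is in the relative interior of a facet, and we take $\eta=0$ instead. The functions
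$$m_i(\alpha)=\mu_1\{t\ge\eta,\ s\le i\delta+\alpha(t-\eta)\}$$
are nondecreasing in $\alpha$. Fix $\delta$ so small that the following hold.
\begin{itemize}
\item[(i)] The halfspace $\{t\le\eta\}$ and all slabs of width at most $\delta$ have $\mu_1$-measure less than $\frac14$.
\item[(ii)] $|m_i(\gamma_j)-(j-\frac12)|<\frac14$ for $1\le i,j\le k$.
\item[(iii)] $(\gamma_k-\gamma_1)\eta<\delta/4$.
\item[(iv)] For some $(d-2)$-simplex $\Delta\subset\R^{d-2}$, the prism $\Delta\times[0,k\delta]\times\{\eta\}$ lies in the relative interior of $K\cap\{t=\eta\}$.
\end{itemize}
For (iv), note that the section of the ball at height $\delta^{3/2}$ has radius of order $\delta^{3/4}$. Let $L_2,\dots,L_d$ be the edges of the prism that are parallel to the $s$-axis, and let
$$\ell_i=\tfrac4\delta\left(s-(i-\tfrac12)\delta-\gamma_i(t-\eta)\right).$$
The hyperplane $\ell_i=0$ crosses the prism, so it meets the interior of $K$.

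Consider a partition as in the statement. Any two parts are weakly separated by the zero set of a nonconstant affine function $h$, and both of them meet every $L_r$. If $h$ did not depend on $s$, it would vanish on every $L_r$, and hence on $\{t=\eta\}$. One of the two parts would then lie in $\{t\le\eta\}$, contrary to (i). So $h$ is strictly monotone along the segments. It follows that the intervals $C_i\cap L_r$ do not overlap, and that they appear in the same order on all the segments. Each has length at least $\delta$. After renumbering, $C_i\cap L_r$ is therefore given by $(i-1)\delta\le s\le i\delta$.

The function separating $C_i$ from $C_{i+1}$ vanishes at the $d-1$ common endpoints of their intervals. So we may write it as
$$h_i=s-i\delta-\alpha_i(t-\eta),$$
with $h_i\le0$ on $C_i$ and $h_i\ge0$ on $C_{i+1}$. For $2\le i\le k-1$ we have $h_{i-1}-h_i=\delta+(\alpha_i-\alpha_{i-1})(t-\eta)$. If $\alpha_i\le\alpha_{i-1}$, then $0\le h_{i-1}\le\delta$ on $C_i\cap\{t\ge\eta\}$, and (i) gives $\mu_1(C_i)<\frac12$. Thus $\alpha_1<\dots<\alpha_{k-1}$.

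In the halfspace $\{t\ge\eta\}$ we now have $h_1>\dots>h_{k-1}$. In this halfspace, then, $h_i\le0$ on $C_1,\dots,C_i$ and $h_i\ge0$ on the other parts. By (i) we get $i-\frac14<m_i(\alpha_i)\le i$, and by (ii) we get $\gamma_i<\alpha_i<\gamma_{i+1}$. Since $t\ge0$ on $K$, condition (iii) shows that on all of $K$
$$\tfrac\delta4\ell_i-h_i=\tfrac\delta2+(\alpha_i-\gamma_i)(t-\eta)>\tfrac\delta4,\qquad
h_i-\tfrac\delta4\ell_{i+1}=\tfrac\delta2+(\gamma_{i+1}-\alpha_i)(t-\eta)>\tfrac\delta4.$$
Hence $\ell_1>\dots>\ell_k$ on $K$, while $\ell_{i+1}<-1$ on $C_i$ and $\ell_i>1$ on $C_{i+1}$. So the partition is layered.\qed

\section{Main proofs}

We begin with Theorem 1, for which we follow the induction of Akopyan, Avvakumov and Karasev \cite{AAK}. The next lemma is their main lemma, with arbitrary continuous functions in place of the additional measures. We give a short cohomological proof. Call a continuous function $\varphi:\B\times[-1,1]\to\R$ a \emph{separator} if $\varphi(C,-1)<0<\varphi(C,1)$ for all $C$.

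\begin{lemma}\label{separator}
Let $d\ge2$, let $\mu$ be a nice measure on $K$, and let $q$ be a prime power. Let $\varphi$ be a separator and let $g:\B\to\R^{d-2}$ be continuous. Then there is a separator $\psi$ with the following property. If $\psi(C,y)=0$, then some power diagram cuts $C$ into parts $P_1,\dots,P_q$ that balance $\mu$ and $g$ and satisfy $\varphi(P_j,y)=0$ for all $j$.
\end{lemma}

\pf Take $X$ from Theorem D. The vector bundle $(X\times W_q^{d-1})/\Sym_q$ over $X/\Sym_q$ has rank $n=(d-1)(q-1)=\dim X$. Its Euler class, with coefficients in the orientation system of the bundle, is thus the only obstruction to a nowhere zero section. By Theorem D this class is nonzero. So is its pullback $e$ to $Y=(X/\Sym_q)\times[0,1]$.

Let $Z$ be the set of pairs $(C,y)$ for which $P(C,x)$ has the required properties for some $x\in X$. It misses $\B\times\{-1,1\}$, and it is closed because $X$ is compact. We show that every path $(C_t,y_t)$ with $y_0=-1$ and $y_1=1$ meets $Z$.

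Consider the $q$ vectors
$$\big(g(P_j(C_t,x)),\ \varphi(P_j(C_t,x),y_t)\big)\in\R^{d-1}.$$
Subtracting their average gives a section of the pulled back bundle over $Y$. The average of their last coordinates is a function $\tau$ on $Y$, negative for $t=0$ and positive for $t=1$. If the path misses $Z$, the zero set of the section is the union of two disjoint compact sets $N_-\subset\{\tau<0\}$ and $N_+\subset\{\tau>0\}$. The pullback of the Thom class by the section lies in
$$H^n(Y,Y\setminus(N_-\cup N_+))\cong H^n(Y,Y\setminus N_-)\oplus H^n(Y,Y\setminus N_+).$$
Hence $e=e_-+e_+$, where $e_\pm$ vanishes on $Y\setminus N_\pm$. Each of these two sets contains an end of the cylinder $Y$. So $e_-=e_+=0$, a contradiction.

The space $\B$ is locally path connected, because its metric balls are closed under Minkowski convex combinations. So the path components of the complement of $Z$ are open. Let $\psi=-\mathrm{dist}(\cdot,Z)$ on the components that meet $\B\times\{-1\}$, and let $\psi=\mathrm{dist}(\cdot,Z)$ elsewhere. This is a separator whose zero set is $Z$.\qed

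\noindent\textbf{Proof of Theorem 1.} Suppose first that $\mu_1$ is nice. After composing with a homeomorphism $\R\to(-1,1)$ we may assume that $|f_1|<1$. Then $\varphi_0(C,y)=y-f_1(C)$ is a separator. Apply Lemma \ref{separator} to $\varphi_0$ with $\mu=\mu_1$, the prime power $q$, and
$$g=(\mu_2,\dots,\mu_a,f_2,\dots,f_b).$$
This gives a separator $\varphi_1$. Write $k/q=p_1\cdots p_m$ as a product of primes. For $i=1,\dots,m$, obtain $\varphi_{i+1}$ by applying the lemma to $\varphi_i$ with the prime $p_i$ and $g=(\mu_2,\dots,\mu_a,0,\dots,0)$.

There is a $y$ with $\varphi_{m+1}(K,y)=0$. Using the lemma repeatedly, we cut $K$ into $p_m$ parts, each of these into $p_{m-1}$ parts, and so on. We reach $k/q$ bodies $C$ that balance all the measures and satisfy $\varphi_1(C,y)=0$. Each of them is cut into $q$ parts that balance the measures and $f_2,\dots,f_b$, and on which $f_1=y$. This is the required partition. It extends to $\R^d$ because all the cuts are made by power diagrams.

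For general $\mu_1$, apply this to $\mu_1+\frac1n\mathrm{vol}|_K$. The volumes of the parts stay bounded away from $0$, since $\mu_1$ is absolutely continuous. Apply Claim \ref{limits} in $K$ and in an unbounded increasing sequence of balls containing $K$. A diagonal subsequence converges to a convex partition of $\R^d$, and all the equalities in $K$ pass to the limit.\qed

We turn to Theorem 2. The arithmetic of $k$ enters through Ram's theorem \cite{Ram}: if $k$ is not a prime power, the numbers $\binom k1,\dots,\binom k{k-1}$ have greatest common divisor $1$.

\begin{lemma}\label{homeo}
If $k$ is not a prime power, there is a homeomorphism $H:\C\to\C$, isotopic to the identity, with the following properties.
\begin{itemize}
\item[(a)] $H(cw)=cH(w)$ for real $c\ge0$, and $H(w)-H(-w)=2w$.
\item[(b)] For $0\le j\le k$, the map $G_j(w)=(k-j)H(w)+jH(-w)$ vanishes only at $w=0$.
\item[(c)] The winding numbers $n_j$ of $G_j$ along the unit circle satisfy $\sum_{j=0}^k\binom kjn_j=0$.
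\end{itemize}
\end{lemma}

\pf Let $t_j=2j/k-1$ and $\Omega=\{z\in\C:|\mathrm{Re}\,z|<1\}\setminus\{t_1,\dots,t_{k-1}\}$. Note that $-t_j=t_{k-j}$. For a loop $\rho$ in $\Omega$ with $\rho(\theta+\pi)=-\rho(\theta)$, define
$$H(w)=w\,(1+\rho(\arg w)),\qquad H(0)=0.$$
Then (a) holds, and $G_j(w)=kw\,(\rho(\arg w)-t_j)$. So (b) holds, and $n_j-1$ is the winding number of $\rho$ around $t_j$.

Start with the circle $\rho_0(\theta)=e^{\ii\theta}/(2k)$. For this loop the sum in (c) is an even number $N$. It equals $2^k$ for odd $k$, and $2^k+\binom k{k/2}$ for even $k$. By Ram's theorem there are integers $c_j$ with $\sum_{j=1}^{k-1}c_j\binom kj=-N/2$. Take a loop $\kappa$ in $\Omega$, based at $\rho_0(0)$, that winds $c_j$ times around $t_j$ for each $j$. On $[0,\pi]$ let $\rho$ traverse $\kappa$ and then the upper half of $\rho_0$. Extend it by $\rho(\theta+\pi)=-\rho(\theta)$. This inserts the loops $\kappa$ and $-\kappa$ into $\rho_0$, so it adds $c_j+c_{k-j}$ to $n_j$ for $0<j<k$. Now (c) holds.

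We may make $\rho$ smooth by convolution with a narrow kernel. Next we multiply its imaginary part by a small positive constant. Neither step affects (a), (b) or (c). If the constant is small enough, then
$$\Big|\frac{d}{d\theta}\arg(1+\tau\rho(\theta))\Big|=\Big|\mathrm{Im}\,\frac{\tau\rho'(\theta)}{1+\tau\rho(\theta)}\Big|<1$$
for all $\theta$ and all $\tau\in[0,1]$. So $\theta+\arg(1+\tau\rho(\theta))$ is strictly increasing. It grows by $2\pi$ in one turn, because $\mathrm{Re}(1+\tau\rho)>0$. Hence every map $H_\tau(w)=w(1+\tau\rho(\arg w))$ is a homeomorphism, and these maps join the identity to $H$.\qed

The heart of the construction is the following system of equations. Each $w_j$ will be computed from one part of a partition. It is essential that $\beta$ involves only two of them.

\begin{lemma}\label{system}
Let $k$ and $H$ be as in Lemma \ref{homeo}. There is a bounded continuous function $\beta:\C^2\to\C$ such that the system
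$$\sum_{j=1}^kH(w_j)=0,\qquad w_j^2+(j-1)=y\quad(j\ne2),\qquad w_2^2+\beta(w_1,w_2)=y$$
has no solution $(y,w_1,\dots,w_k)\in\C^{k+1}$.
\end{lemma}

\pf Consider the complex curve
$$M=\{(y,w_1,w_3,\dots,w_k):\ w_j^2=y-(j-1)\text{ for all }j\ne2\}.$$
It is a Riemann surface, with local coordinate $w_j$ where $w_j=0$ and local coordinate $y$ elsewhere. It is connected, since moving $y$ around $j-1$ changes the sign of $w_j$ and of no other coordinate. For the same reason, if $R^2>k$ then $M_R=M\cap\{|w_1|\le R\}$ is a compact connected oriented surface with boundary. On $M$ we have $y=w_1^2$, and we define the continuous maps
$$w_2=H^{-1}\Big(-\sum_{j\ne2}H(w_j)\Big),\qquad\Theta=w_2^2-w_1^2,\qquad\iota=(w_1,w_2).$$
We must find $\beta$ such that $\Theta+\beta\circ\iota$ has no zeros on $M$.

First we show that $\iota$ is almost injective. Let $D\subset M$ be the union of the zero sets of the holomorphic functions $\sum_{j\in A}w_j$ over all nonempty $A\subset\{3,\dots,k\}$. None of these functions is identically zero, since $M$ is invariant under changing the sign of a single $w_j$. So $D$ meets each $M_R$ in a finite set. Two different points with the same image under $\iota$ have the same $y$. They therefore differ by changing the signs of the $w_j$ with $j$ in some such set $A$. They also have the same $w_2$, so by (a)
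$$0=\sum_{j\in A}\big(H(w_j)-H(-w_j)\big)=2\sum_{j\in A}w_j.$$
Thus both points lie in $D$.

Next we compute the degree of $\Theta$. The set $M\cap\{|w_1|\ge R\}$ has $2^{k-2}$ components, one for each choice of signs $\epsilon_3,\dots,\epsilon_k$. Each is parametrized by $w=w_1$, with
$$w_j=\epsilon_jw\sqrt{1-(j-1)/w^2}\qquad(j\ge3),$$
where we take the principal square root. Put $\epsilon_1=1$, choose a sign $\epsilon_2$, and let $m$ be the number of minus signs among $\epsilon_1,\dots,\epsilon_k$. Since $H$ is continuous and positively homogeneous,
$$H(w_2)-H(\epsilon_2w)=-G_m(w)+o(|w|)\qquad\text{as }|w|\to\infty.$$
By (b), $|G_m(w)|/|w|$ is bounded below by a positive constant. So for large $R$ the left side has no zeros with $|w|\ge R$, and it has winding number $n_m$ along $|w|=R$. The same holds for $w_2-\epsilon_2w$, because $H_\tau(w_2)-H_\tau(\epsilon_2w)$ does not vanish during an isotopy $H_\tau$ from the identity to $H$. Fix such an $R$ with $D\cap\partial M_R=\emptyset$.

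We have $\Theta=(w_2-w)(w_2+w)$, so $\Theta$ has no zeros with $|w_1|\ge R$. Its total winding number along $\partial M_R$ is the sum of the numbers $n_m$ over all sign vectors with $\epsilon_1=1$. Since $G_{k-m}(w)=G_m(-w)$, we have $n_{k-m}=n_m$. So this total equals
$$\frac12\sum_{m=0}^k\binom kmn_m=0.$$

By Hopf's extension theorem, there is a continuous map $\Theta':M\to\C\setminus\{0\}$ that agrees with $\Theta$ where $|w_1|\ge R$. We may assume that $\Theta'=1$ on the finite set $D\cap M_R$, after multiplying it by $e^\phi$ for a suitable continuous $\phi$ supported in the interior of $M_R$. Then $\Theta'-\Theta$ has compact support and is constant on the fibers of $\iota$. The map $\iota$ is proper, so $\iota(M)$ is closed and $\Theta'-\Theta=\beta\circ\iota$ for a bounded continuous function $\beta$ on $\iota(M)$. Tietze's theorem extends $\beta$ to $\C^2$.\qed

We can now build the counterexample.
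\medskip

\noindent\textbf{Proof of Theorem 2.} Assume that $\mu_1(K)=k$, and take $\lambda_r$ and $\ell_j$ from Claim \ref{layers}. For $2\le r\le d$, choose nice measures $\mu_r^n$ of mass $k$ on $K$ that converge weakly to $\lambda_r$. For large $n$, every convex partition into $k$ parts that balances $\mu_1,\mu_2^n,\dots,\mu_d^n$ is layered after renumbering. Otherwise, by Claim \ref{limits}, a sequence of exceptions would converge to a partition as in Claim \ref{layers}, which is impossible because being layered is an open condition. Fix such an $n$ and write $\mu_r=\mu_r^n$.

For a Borel set $A$ define
$$w(A)=H^{-1}\big((\mu_{d-1}(A)-1)+\ii\,(\mu_d(A)-1)\big).$$
Let $E$ be the compact space of convex partitions of $K$ into $k$ parts that balance $\mu_1,\dots,\mu_{d-2}$. Let $U\subset E$ be the open set of those that are layered after renumbering. Every partition in $E$ satisfies
\begin{equation}\label{zerosum}
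\sum_{j=1}^kH(w(C_j))=0.
\end{equation}
Suppose that a partition in $E$ balances $w^2$. Then there is a $w_0$ with $w(C_j)=\pm w_0$ for all $j$, and (\ref{zerosum}) says that $G_m(w_0)=0$ for some $m$. So $w_0=0$. The partition then balances all $d$ measures, and it lies in $U$. By compactness there is a $c>0$ such that
\begin{equation}\label{gap}
\max_{i,j}|w(C_i)^2-w(C_j)^2|\ge c\qquad\text{on }E\setminus U.
\end{equation}

Let $S_j=K\cap\{|\ell_j|\le1\}$, which has nonempty interior. For a convex body $C$ define
$$\chi_j(C)=\frac{\mu_1(C\cap S_j)}{\mu_1(S_j)},\qquad v(C)=w\big(\{\ell_2\le0\}\setminus C\big).$$
These are continuous in $C$. In a layered partition $S_j$ meets only $C_j$. So $\chi_j(C_j)=1$, and $\chi_j(C_i)=0$ for $i\ne j$. We also have $C_1\subset K\cap\{\ell_2\le0\}\subset C_1\cup C_2$, so $v(C_2)=w(C_1)$. With $\beta$ from Lemma \ref{system} and $\varepsilon>0$, let
$$f(C)=w(C)^2+\varepsilon^2\Big[\sum_{j\ne2}(j-1)\chi_j(C)+\chi_2(C)\,\beta\Big(\frac{v(C)}\varepsilon,\frac{w(C)}\varepsilon\Big)\Big].$$
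The bracket is bounded independently of $C$ and $\varepsilon$. Fix $\varepsilon$ so small that $|f-w^2|<c/2$.

By (\ref{gap}), no partition in $E\setminus U$ balances $f$. Suppose that a layered partition in $E$ balances $f$, and call the common value $\varepsilon^2y$. By (\ref{zerosum}) and the homogeneity of $H$, the numbers $y$ and $w_j=w(C_j)/\varepsilon$ solve the system of Lemma \ref{system}. This is impossible. So we may take $f_1=\mathrm{Re}\,f$ and $f_2=\mathrm{Im}\,f$.\qed

\noindent\textbf{Proof of Corollary 1.} The positive cases are Theorems A, B and C. If $b\ge2$, then $d\ge3$ and $a\le d-2$. If moreover $k$ is not a prime power, apply Theorem 2 and regard $\mu_{a+1},\dots,\mu_{d-2}$ as continuous functions.\qed

By moving the auxiliary measures to the boundary of $K$, we obtain functions that depend only on the shape of a part.

\begin{stmt}{Corollary 2.}
Suppose that $d\ge3$ and that $k$ is not a prime power. There are a convex body $K\subset\R^d$ and $d-1$ continuous functions, invariant under all isometries of $\R^d$, that are not balanced by any convex partition of $K$ into $k$ parts of equal volume.
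\end{stmt}

\pf Let $Q=\{a_0\le0,\dots,a_d\le0\}$ be a simplex with distinct edge lengths, where the $a_j$ are affine functions. Apply Claim \ref{layers} to the normalized volume on $Q$, with the segments in $\partial Q$. The sets $K_n=\{\sum_je^{na_j}\le1\}$ converge to $Q$, and for large $n$ they are convex bodies with real analytic boundary. For large $n$ they also have no nontrivial symmetry. Indeed, a nontrivial symmetry has a power whose linear part has an eigenvalue with nonpositive real part, and a limit of such maps would be a nontrivial symmetry of $Q$.

Choose measures $\mu_r^n$ of mass $k$ on $\partial K_n$, absolutely continuous with respect to surface area, that converge weakly to $\lambda_r$. By analyticity, the surface area of $\partial K_n$ vanishes on hyperplanes. As before, Claims \ref{limits} and \ref{layers} let us fix a large $n$ such that every convex partition of $K=K_n$ into $k$ parts that balances volume and all the $\mu_r=\mu_r^n$ is layered after renumbering. We may assume that each hyperplane $\ell_j=0$ meets the interior of $K$. Then $\sigma(S_j)>0$, where $\sigma$ is the surface area on $\partial K$. Define $f$ as in the proof of Theorem 2, using $\sigma$ instead of $\mu_1$ in $\chi_j$.

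Let $V$ be the compact set of parts of convex partitions of $K$ into $k$ parts of equal volume. Every finite Borel measure $\nu$ on $K$ that vanishes on hyperplanes is continuous on $V$. Indeed, for a convergent sequence of partitions we have $\nu(C_i)\ge\limsup\nu(C_i^n)$ by Claim \ref{limits}, and the values on each partition add up to $\nu(K)$. The proof of Theorem 2 therefore applies. It shows that
$$\Phi=(\mu_2,\dots,\mu_{d-2},\mathrm{Re}\,f,\mathrm{Im}\,f):V\to\R^{d-1}$$
is continuous and is not balanced by any partition into $k$ parts of equal volume.

Suppose that $C$ and $gC$ lie in $V$, where $g$ is an isometry. If $\sigma(C)=\sigma(gC)=0$, then $\Phi(C)=\Phi(gC)$ by construction. Otherwise we may assume that $\sigma(C)>0$. Each member of $V$ is the intersection of $K$ with the $k-1$ halfspaces that separate it from the other parts. So $C$ contains an open piece of $\partial K$. Its image under $g$ lies in $\partial(gC)$, which is covered by $\partial K$ and finitely many hyperplanes. Hyperplanes meet $g(\partial K)$ in nowhere dense sets, so an open piece of $g(\partial K)$ lies in $\partial K$. By analytic continuation $gK=K$, and $g$ is the identity.

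Hence $\Phi$ is a continuous function on a compact subset of the metric space of congruence classes of convex bodies. Tietze's theorem extends it to the whole space.\qed

For Theorem 3 we use most of the functions to give each part information about the others. Adding functions to constrain a solution is in the spirit of \cite{BFZ}, and the passage from partitions to their centers of mass is taken from \cite{BZ}.
\medskip

\noindent\textbf{Proof of Theorem 3.} Let $n=d-s$, so that $n\ge2(k-1)s+1$. Place the $\mu$-center of mass of $K$ at the origin, and write the center of mass of $C\in\B$ as $(p(C),u(C))\in\R^s\times\R^n$. In a partition that balances $\mu$, the $k$ centers are distinct and have sum zero. By compactness their mutual distances are at least $2\delta$ for some fixed $\delta>0$.

We need a continuous map $h:\R^s\to\R^n$ such that the average $\bar h(\mathbf p)=\frac1k\sum_jh(p_j)$ determines any tuple $\mathbf p=(p_1,\dots,p_k)$ with sum zero, up to order. The map $\R^s\to\R^N$ given by all monomials of degree at most $k$ has this property. Indeed, by Newton's identities its average determines the polynomial $\prod_j(t-\langle p_j,x\rangle)$ in $t$ and $x$. We may add zero coordinates so that $N\ge n$. The differences of two averages form a smooth image of $\R^{2(k-1)s}$. If $N>n$, the lines that they span do not cover $\R^N$, by Sard's theorem. Projecting along a missing line keeps the property. Repeating this gives $h$.

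By Theorems D and E there is an equivariant map $(\Psi_1,\dots,\Psi_k):F(\R^s,k)\to(\R^2)^k$ whose components are never all equal. Let $T$ be the compact set of $k$-tuples in the projection of $K$ to $\R^s$ with sum zero and mutual distances at least $\delta$. The rule
$$G(p_j,\bar h(\mathbf p))=\Psi_j(\mathbf p)\qquad(\mathbf p\in T,\ 1\le j\le k)$$
is consistent, by equivariance and the choice of $h$. It defines a continuous map on a compact set, which we extend to $G:\R^s\times\R^n\to\R^2$. Define
$$\Phi(C)=h(p(C))+u(C)/\varepsilon\in\R^n,\qquad\Phi'(C)=G(p(C),\Phi(C))\in\R^2,$$
and extend these $n+2$ functions from the closed set $\B$ to all convex bodies.

Suppose that a partition balances $\mu$ and $\Phi$, and put $p_j=p(C_j)$. Since $\sum_ju(C_j)=0$, the common value of $\Phi$ is $\bar h(\mathbf p)$. So $u(C_j)=\varepsilon(\bar h(\mathbf p)-h(p_j))$. As $h$ is bounded on the projection of $K$, we can fix $\varepsilon>0$ in advance so that this forces $|u(C_j)|\le\delta/2$. Then $\mathbf p\in T$, and the values $\Phi'(C_j)=\Psi_j(\mathbf p)$ are not all equal.\qed

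\section{Remarks on the proofs}

For $k=6$, the loop $\kappa$ in Lemma \ref{homeo} can wind $-7$ times around $t_1$ and around no other $t_j$. This gives $(n_0,\dots,n_6)=(1,-6,1,2,1,-6,1)$. If $k$ is a power of a prime $p$, the degree computed in Lemma \ref{system} is congruent to $1$ modulo $p$ for every choice of $\rho$, in agreement with Theorem B.

By compactness, the conclusion of Theorem 2 survives small uniform perturbations of $f_1$ and $f_2$ on the parts of the partitions in $E$. By the Stone--Weierstrass theorem, both functions can therefore be taken to be polynomials in finitely many moments $\int_Cx^\alpha\,d\mu_1$.

In Theorem 1 the vector $(f_1,\dots,f_b)$ takes at most $k/q$ values on the parts. If $b\ge2$ and $k$ is twice an odd prime power, this gives two values, which is optimal by Theorem 2. We do not know the optimal number for the other $k$ that are not prime powers.

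Corollary 1 settles the case $a+b=d$, but we have not settled the case $a+b<d$. Suppose that $d\ge3$ and that $k$ is not a prime power. The largest number of arbitrary continuous functions that can always be balanced together with one measure is at least $1$. By Theorems 2 and 3 it is at most $\min\{d-2,\ d+1-\lfloor\frac{d-1}{2k-1}\rfloor\}$. So it equals $1$ for $d=3$, and we do not know whether it exceeds $1$ in any dimension. Our examples also leave the problem open for particular functions, such as surface area and mean width in $\R^3$.

\end{document}
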